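\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\h}{\mathfrak h}
\newcommand{\oo}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\rr}{\mathbf r}
\newcommand{\cl}{\mathrm{Cl}}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
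\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Shapes and realizable classes of rings of integers
with arbitrary Galois group over large number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract -} {\small Let $G$ be any finite group. The ring of
integers of a tame $G$-Galois extension of a number field $k$ is a Euclidean
lattice with an action of $\oo_k[G]$, and this lattice determines its Steinitz
class, its Galois module class and its shape. We define an explicit reductive
group $H$ of units of the group algebra. For every $k$ containing a number
field which depends only on $G$, we prove that these lattices lie in finitely
many closed orbits of $H$ and are dense, up to scaling, in the orbit of
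$\oo_k[G]$. Thus the shapes of the isotypic components can be approximated
arbitrarily and independently, apart from dualities forced by fixed point free
representations. Over the same fields, the set of realizable Galois module
classes contains the $\exp(G)$-th power of the group it generates, and it is a
group when $G$ is $\SL_2(q)$ or $\PSL_2(q)$ with $q\geq4$.}

\section{Introduction}

Let $K/k$ be a tame Galois extension of number fields with group $G$. By
Noether's theorem $\oo_K$ is a locally free $\oo_k[G]$-module, so it has a
class $[\oo_K]$ in the locally free class group $\cl(\oo_k[G])$. Forgetting
the action of $G$, one recovers the Steinitz class of $K/k$. The set of
realizable classes is
\[R(k,G)=\{[\oo_K]:\ K/k\text{ a tame $G$-Galois field extension}\}.\]
The following conjecture originates in the work of McCulloh.

\begin{conjecture}\label{conj}
The set $R(k,G)$ is always a subgroup of $\cl(\oo_k[G])$.
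\end{conjecture}

It implies the corresponding conjecture for Steinitz classes. For these,
Caputo and Cobbe \cite{CC} gave an explicit upper bound $\mathcal W(k,G)$ and
showed that it is attained for $A'$-groups of odd order and for groups of
order dividing $\ell^4$, with $\ell$ an odd prime. Conjecture \ref{conj}
itself was proved for abelian groups by McCulloh \cite{Mc}. Agboola and
McCulloh \cite{AM} proved it for groups of odd order, provided that $\#G$ is
prime to the class number of $k$ and that $k$ contains no nontrivial $\#G$-th
root of unity. Other solvable groups are studied for instance in \cite{BGS}
and \cite{BS}.

The ring $\oo_K$ also carries the Minkowski metric. Over $\Q$, the resulting
lattice shapes are equidistributed for $S_n$-fields of degree $n=3,4,5$, by
work of Terr \cite{Te} and of Bhargava and Harron \cite{BH}. The latter authors
ask what happens for other Galois groups, even heuristically. Answers are
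available in special families, such as Galois quartic fields \cite{HH} and
tame abelian fields \cite{Ray}. For general $G$, the arithmetic class groups of
\cite{CPT} and \cite{AB} record the determinants of the metric on the isotypic
components, but not the shapes of these components.

In this paper we study the whole metrized Galois module $\oo_K$ for an
\emph{arbitrary} finite group. Existence results over every base field would
solve the inverse Galois problem. We obtain them over every number field
containing a certain field $k_0$ which depends only on $G$.

In Section \ref{restrictions} we introduce the algebraic group $H$ generated by
the logarithms of the elements of $G$, and we compute its derived group. We
show that the Minkowski lattices of tame $G$-Galois extensions lie in finitely
many closed $H$-orbits (Theorem \ref{upper}). Section \ref{covers} is
geometric. We construct a $G$-cover of the projective line in which each
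isotypic bundle is a sum of copies of one line bundle, together with a family
of modifications whose transition matrices fill a dense subset of $H$.

In Section \ref{construction} we specialize this cover and prove our main
result, Theorem \ref{main}: up to scaling, the rings of integers are dense in
the $H$-orbit of $\oo_k[G]$, and in an orbit belonging to each class of an
explicit subgroup of $\cl(\oo_k[G])$. It has two consequences. First, every
invariant metric on $\oo_k[G]$ is, up to scaling its isotypic components, a
limit of metrics of rings of integers if and only if $G$ has no character of a
special fixed point free kind (Theorem \ref{shapes}). Simple groups, symmetric
groups and groups of prime power order satisfy this condition. Second,
Conjecture \ref{conj} holds for $k\supseteq k_0$ away from the primes dividing
$\#G$ (Theorem \ref{classes}). In Section \ref{perfect} we prove the full
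conjecture over large fields for a class of perfect groups which includes
$\SL_2(q)$ and $\PSL_2(q)$ for all $q\geq4$.

We do not make $k_0$ explicit, and we prove density rather than
equidistribution. For general $G$ we do not decide exactly which of the
finitely many orbits occur, and we do not prove Conjecture \ref{conj} at the
primes dividing $\#G$.

Several ideas come from elsewhere. Resolvends and their Stickelberger
factorization are used as in \cite{Mc} and \cite{AM}. Lemma \ref{GM} adapts the
Grauert--M\"ulich argument; related arguments for isomonodromic deformations
appear in \cite{BHH} and \cite{LL}. Deopurkar and Patel \cite{DP} solve a
geometric analogue of our problem for covers without a prescribed group. The
ramification of specializations was described by Beckmann \cite{Be}, and
Kedlaya \cite{Ke} used rational branch points to make a squarefree sieve
possible.

\section{Some restrictions on the rings of integers of tame Galois extensions}
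\label{restrictions}

Throughout, $G$ is a nontrivial finite group of exponent $e$. We write
$G^*=G\setminus\{1\}$, $o(g)$ for the order of $g$, and $\zeta=\exp(2\pi i/e)$.
\emph{The number field $k\subset\C$ is always totally complex and contains
$\zeta$.} The letter $\chi$ runs over the irreducible characters of $G$, and
$V_\chi$ is a representation over $\Q(\zeta)$ affording $\chi$. We write
$\Det_\chi$ for the determinant on $V_\chi$ and $\Det=(\Det_\chi)_\chi$.

Let $E=\sum_\lambda\lambda\,\epsilon_\lambda$ be the spectral decomposition of
a semisimple element of the group algebra with eigenvalues in $\frac1e\Z$. We
set
\[\lfloor E\rfloor=\sum\lfloor\lambda\rfloor\epsilon_\lambda,\qquad
z^E=\sum z^\lambda\epsilon_\lambda,\]
a choice of $z^{1/e}$ being understood.

\begin{definition}
For $g\in G$, let $L_g\in\Q(\zeta)[\langle g\rangle]$ be the element which acts
as $b/e$ on the $\zeta^b$-eigenspace of $g$, for $0\leq b<e$. Let $H$ be the
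algebraic group of units of the group algebra generated by the cocharacters
$z\mapsto z^{eL_g}$, and let $\h\subseteq\C[G]$ be its Lie algebra.
\end{definition}

The group $H$ is connected and defined over $\Q(\zeta)$, and $\h$ is generated
by the $L_g$. Since $\exp(2\pi iL_g)=g$, we have $G\subseteq H$. For $m\geq1$,
\begin{equation}\label{floor}
\lfloor mL_g\rfloor=mL_g-L_{g^m}.
\end{equation}

\begin{lemma}\label{span}
Let $\epsilon_g$ be the average of the elements of $\langle g\rangle$. The
$\C$-span of the $L_g$ equals the span of the elements $g-g^{-1}$ and
$1-\epsilon_g$. In particular $H$ is defined over $\Q$.
\end{lemma}

\begin{proof}
Let $n=o(g)$. Fourier inversion on $\langle g\rangle$ gives
\[L_g+L_{g^{-1}}=1-\epsilon_g,\qquad
L_g-L_{g^{-1}}=\frac in\sum_{j=1}^{n-1}\cot(\pi j/n)\,g^j.\]
It remains to show that $g-g^{-1}$ lies in the span of the logarithms. By
induction on $n$, this holds for $g^j-g^{-j}$ when $(j,n)>1$. Hence, for every
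odd Dirichlet character $\theta$ modulo $n$, the span contains
\[\sum_b\bar\theta(b)\sum_j\cot(\pi j/n)\,g^{bj}
=\frac{2n}{\pi}L(1,\theta)\sum_b\bar\theta(b)g^b,\]
where $b$ and $j$ run over $(\Z/n\Z)^\times$. We conclude because
$L(1,\theta)\neq0$.
\end{proof}

\begin{definition}
We call $\chi$ \emph{free} if every element of $G$ acts on $V_\chi$ either
trivially or without nonzero fixed vectors. A free character of degree $>1$ is
called \emph{exceptional} unless it is real valued of degree $2$.
\end{definition}

We use one fact from the classification of spherical space forms: a free
irreducible complex representation of degree $>1$ cannot be realized over $\R$
\cite[Theorem 7.2.18]{Wo}.

\begin{proposition}\label{structure}
The group $H$ is reductive, and its derived group $H'$ is the direct product of
the following groups:
\begin{enumerate}
\item $\SL(V_\chi)$, for each $\chi$ which is not free;
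\item $\mathrm{Sp}(V_\chi)$, for each free real valued $\chi$ of degree $>1$;
\item one copy of $\SL(V_\chi)$, acting on $V_{\bar\chi}$ by duality, for each
pair of free characters $\chi\neq\bar\chi$.
\end{enumerate}
In particular $H'=\prod_\chi\SL(V_\chi)$ if and only if $G$ has no exceptional
character. Moreover $H^1(F,H)$ is trivial for every field $F\supseteq\Q(\zeta)$.
\end{proposition}

\begin{proof}
Write $\R[G]$ as a product of matrix algebras $M_n(D)$, with $D=\R$, $\C$ or
$\mathbb H$, so that $g\mapsto g^{-1}$ becomes the conjugate transpose. The
elements $g-g^{-1}$ span the Lie algebra
$\mathfrak k=\bigoplus\mathfrak u_n(D)$ of skew-hermitian elements (compare
\cite{CT}). A bracket of hermitian elements is skew-hermitian. So, by Lemma
\ref{span}, $\h$ is the complexification of $\mathfrak k\oplus\mathfrak s$,
where $\mathfrak s$ is the $\mathfrak k$-module generated by the
$1-\epsilon_g$.

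For $n\geq2$ the traceless hermitian matrices in a factor $M_n(D)$ form a
nontrivial irreducible real $\mathfrak u_n(D)$-module, on which the other
summands of $\mathfrak k$ act trivially. This module occurs once among the
hermitian elements. It therefore lies in $\mathfrak s$ if some $\epsilon_g$ is
nonscalar in that factor, that is, if the corresponding characters are not
free. Otherwise $\mathfrak s$ projects to scalars in that factor.

Consequently $\mathfrak k\oplus\mathfrak s$ is the sum of a subspace of the
centre of $\R[G]$, of $\mathfrak{sl}_n(D)$ for the factors which are not free,
and of the derived algebra of $\mathfrak u_n(D)$ for the free ones. In a free
factor, $D=\R$ forces $n=1$. Complexifying gives the description of $H$.

The torus $H/H'$ is generated by cocharacters defined over $\Q(\zeta)$, so it
is split over that field. Split tori, special linear groups and symplectic
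groups have trivial $H^1$, whence the last assertion.
\end{proof}

We next recall the formalism of resolvends \cite[Section 2]{AM}. Let $K$ be a
$G$-Galois algebra over a field $F$. An $F$-homomorphism $\tau:K\to\bar F$
defines $\rho:\gal(\bar F/F)\to G$ by $\sigma\tau=\tau\rho(\sigma)$. The map
\[\rr(\beta)=\sum_{g\in G}\tau(g\beta)g^{-1}\]
is an isomorphism of left $F[G]$-modules from $K$ onto
\[\{X\in\bar F[G]:\ \sigma X=X\rho(\sigma)\text{ for all }\sigma\}.\]
The element $\beta$ generates a normal basis if and only if $\rr(\beta)$ is
invertible. Changing $\tau$ multiplies $\rr$ on the right by an element of $G$.

\begin{lemma}\label{local}
Let $F$ be the completion of $k$ at a prime above $p$, with uniformizer
$\varpi$, and let $\oo^{nr}$ be the ring of integers of its maximal unramified
extension $F^{nr}$. Let $K$ be a $G$-Galois algebra over $F$.
\begin{enumerate}
\item If $p\nmid o(g)$ and $\rr(\beta)\in\oo^{nr}[G]^\times\varpi^{L_g}$, then
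$K/F$ is tame with inertia group $\langle g\rangle$, and $\oo_K=\oo_F[G]\beta$.
\item If $K/F$ is tame, then $\oo_K$ has a generator with resolvend
$u\varpi^{L_g}$, where $u\in\Z_p^{nr}[G]^\times$ and the Frobenius of $F$
multiplies $u$ on the right by an element of $G$.
\item If $p\nmid\#G$, then $\oo_K$ has a generator with resolvend in
$H(\bar F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=o(g)$. We have $\sigma(\varpi^{L_g})=\varpi^{L_g}\kappa_g(\sigma)$,
where $\kappa_g$ is the Kummer character of $\varpi^{1/n}$ with values in
$\langle g\rangle$. In (1), $\rho$ therefore agrees with $\kappa_g$ on inertia,
and $K\otimes F^{nr}$ is induced from $F^{nr}(\varpi^{1/n})$. The element
$\frac1n\sum_{b=0}^{n-1}\varpi^{b/n}$ of this factor generates a normal
integral basis, and its resolvend is $\varpi^{L_g}$. So $\beta$ generates over
$\oo^{nr}[G]$, hence over $\oo_F[G]$.

If $K/F$ is tame, choose $g$ so that $\rho=\kappa_g$ on inertia. Since
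$\zeta\in F$, the image of $\rho$ is abelian, and $\rho\kappa_g^{-1}$ is an
unramified homomorphism. Let $\gamma$ be its value on Frobenius. For (2), take
$u\in\Z_p^{nr}[\langle\gamma\rangle]^\times$ to be the resolvend of a normal
integral basis generator of the unramified extension of degree $o(\gamma)$ of
$F\cap\Q_p^{nr}$. For (3), Kummer theory allows us to use instead
$u=\varepsilon^{L_\gamma}$ with $\varepsilon\in\oo_F^\times$. In both cases (1)
applies to $u\varpi^{L_g}$.
\end{proof}

Put $k_\infty=k\otimes\R=\prod_{v\mid\infty}\C$. For a $G$-Galois extension
$K/k$, the resolvends at the infinite places give an isomorphism
$\rr_\infty:K\otimes\R\to k_\infty[G]$. The lattice
\[\cL(K)=\rr_\infty(\oo_K)\subset k_\infty[G]\]
is the Minkowski lattice of $\oo_K$, with $\oo_k[G]$ acting on the left. The
group $H(k_\infty)$ acts on the right on the space of lattices in
$k_\infty[G]$. The orbit of $\cL(K)$ is independent of the choices made.

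\begin{theorem}\label{upper}
The lattices $\cL(K)$ of the tame $G$-Galois extensions of $k$ lie in finitely
many closed orbits of $H(k_\infty)$.
\end{theorem}

\begin{proof}
Since $H^1(k,H)$ is trivial, there is $\alpha\in K$ with
$\rr(\alpha)\in H(\bar k)$. Write $\oo_K=I\alpha$ with $I\subset k[G]$. Then
$\cL(K)\in I\cdot H(k_\infty)$. Locally $I_\p=\oo_\p[G]c_\p$, where
$c_\p=\rr(\beta_\p)\rr(\alpha)^{-1}$ and $\beta_\p$ is a local generator.

For $\p\nmid\#G$ we can take $c_\p\in H(k_\p)$, by Lemma \ref{local}. For
$\p\mid\#G$ there are finitely many local homomorphisms $\rho$. Fixing
$\rr(\beta_\p)$ for each of them, we see that $c_\p$ lies in one of finitely
many cosets $bH(k_\p)$. Hence $I$ lies in finitely many orbits of the group of
finite adelic points of $H$. Each is a finite union of $H(k)$-orbits, because
class numbers of linear algebraic groups are finite \cite[Theorem 5.1]{Bo}.

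Finally, a reductive $\Q$-subgroup of $\mathrm{GL}(I\otimes\Q)$ is the
stabilizer of a rational vector in some representation. The orbit of this
vector under $\mathrm{GL}(I)$ is discrete, so the orbit of $I$ under the real
points of the subgroup is closed.
\end{proof}

We turn to classes. Let $J_k$ be the group of finite id\`eles of $k$.
Fr\"ohlich's description \cite[Chapter I]{Fr} reads
\[\cl(\oo_k[G])=\prod_\chi J_k\Big/\Big(\prod_\chi k^\times\cdot
\prod_\p\Det(\oo_\p[G]^\times)\Big),\]
and the ideal with completions $\oo_\p[G]c_\p$ is represented by
$(\Det\,c_\p)_\p$.

Let $[g]$ denote the conjugacy class of $g$. Let $\Lambda$ be the group of
formal sums $\lambda=\sum n_g[g]$ with trivial image in $G^{ab}$, and let
$\Lambda_0$ be the subgroup generated by the elements $m[g]-[g^m]$ with
$m\geq1$. Note that $[1]$ and all the $e[g]$ lie in $\Lambda_0$. McCulloh's
Stickelberger pairing
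\[\langle\chi,\lambda\rangle=\sum n_g\chi(L_g)\]
is integral on $\Lambda$, since $\exp(2\pi i\chi(L_g))=\Det_\chi(g)$.

\begin{definition}
For $z\in J_k$ and $\lambda\in\Lambda$, let $[z,\lambda]\in\cl(\oo_k[G])$ be
the class of $(z^{\langle\chi,\lambda\rangle})_\chi$. Let $\St(k,G)$ be the
group generated by all these classes, and $\St_0(k,G)$ the subgroup generated
by those with $\lambda\in\Lambda_0$.
\end{definition}

The symbol $[z,\lambda]$ is bilinear, and it depends only on the image of $z$
in a certain ray class group. So $z$ can always be replaced by a uniformizer
$\varpi_\p$, or by an inverse uniformizer, for infinitely many primes $\p$.

\begin{remark}
The trace of $L_g$ in the regular representation is
$\frac{o(g)-1}{2}\frac{\#G}{o(g)}$. These are the exponents in the definition
of $\mathcal W(k,G)$ in \cite{CC}.
\end{remark}

\begin{proposition}\label{upperclasses}
If $\xi\in R(k,G)$, then $\xi^e\in\St_0(k,G)$. If $G$ is perfect, then
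$R(k,G)\subseteq\St(k,G)$.
\end{proposition}

\begin{proof}
Let $f$ be a positive integer killing $G^{ab}$, and let $\alpha$ generate a
normal basis of a tame extension $K/k$. By Lemma \ref{local}, $\oo_K$ has local
generators $c_\p\alpha$ with $c_\p\rr(\alpha)=u_\p\varpi_\p^{L_{g_\p}}$. The
element $\Det(\rr(\alpha))^f$ lies in $\prod_\chi k^\times$, and
$\Det(u_\p^f)$ is unchanged when Frobenius is applied to $u_\p$.

Taylor's fixed point theorem \cite[Chapter 8]{Ta} says the following. Let
$F'/F_0$ be an extension of fields which are finite and unramified over $\Q_p$,
and let $u\in\oo_{F'}[G]^\times$ satisfy $\Det(\sigma u)=\Det(u)$ for all
$\sigma\in\gal(F'/F_0)$; then $\Det(u)\in\Det(\oo_{F_0}[G]^\times)$. Applying
it to $u_\p^f$, we get
\[[\oo_K]^f=\prod_\p\big[\varpi_\p,f[g_\p]\big].\]
Take $f=e$, or $f=1$ when $G$ is perfect.
\end{proof}

\section{Balanced covers of the projective line}\label{covers}

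For $X,Y\in\C[G]$, let $(X,Y)$ be the trace of $XY$ in the regular
representation. Let $X\mapsto X^\dagger$ be the antilinear extension of
$g\mapsto g^{-1}$. The $L_g$ are self-adjoint, so $\h^\dagger=\h$. Hence
$(X,Y^\dagger)$ is a positive definite hermitian form on $\h$, and $(\ ,\ )$ is
a nondegenerate invariant form on $\h$.

We treat two families $(E_g)_{g\in G^*}$ at the same time:
\[\text{(I)}\quad E_g=L_g,\qquad\qquad
\text{(II)}\quad E_g=-\lfloor2L_g\rfloor.\]
In both cases the $E_g$ are nonzero and self-adjoint, their sum is central, and
they generate $\h$. In case (II) the last point follows from (\ref{floor}),
which gives $L_g=-\sum_{j\geq0}2^{-j-1}E_{g^{2^j}}$, the term for the identity
element being zero.

Let $M$ be a positive multiple of $2e\#G$. Form a list $g_1,\dots,g_n$ by
writing down each pair $(g,g^{-1})$, $g\in G^*$, exactly $M/2$ times. Every
element of $G^*$ occurs $M$ times. Put
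\[E_j=E_{g_j},\qquad\gamma_j=\exp(2\pi iE_j),\qquad\mu=\sum_{j=1}^nE_j.\]
Then $\mu$ is central with integer eigenvalues. We have $\gamma_j=g_j$ in case
(I) and $\gamma_j=1$ in case (II).

Let $U$ be a small polydisc of tuples $a=(a_1,\dots,a_n)$ of distinct nonzero
complex numbers. Put $z_j=x-a_j$, and let $D_j\subset\PP^1\times U$ be the
divisor $z_j=0$. Fix a standard system of paths from $0$ to the $a_j$ and to
$\infty$. The complement of the $D_j$ has a connected Galois covering with
monodromies $\gamma_j$. Multivalued functions will be functions on this
covering, and the paths determine which branch is meant near $D_j$ and near
$\infty$.

\begin{definition}
A \emph{fundamental matrix} at $a\in U$ is a multivalued holomorphic map
$\Phi:\C\setminus\{a_1,\dots,a_n\}\to H(\C)$, with monodromies
$\Phi\mapsto\Phi\gamma_j$ and with $\Phi(0)=1$, such that
$C_j=\Phi z_j^{-E_j}$ and $x^{-\mu}\Phi$ extend to holomorphic maps into
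$H(\C)$ at $a_j$ and at $\infty$ respectively. We then write
\[c_j=C_j(a_j),\qquad A_j=c_jE_jc_j^{-1},\qquad
\Phi_\infty=(x^{-\mu}\Phi)(\infty).\]
\end{definition}

To prove existence we use three vector bundles on $\PP^1\times U$, whose
sections are multivalued holomorphic functions off the $D_j$.
\begin{itemize}
\item Sections of $\cE$ are $\C[G]$-valued functions $s$ with monodromies
$s\mapsto s\gamma_j$, such that $sz_j^{-E_j}$ is holomorphic along $D_j$.
\item Sections of $\cA$ are $\h$-valued functions $\phi$ with monodromies
$\phi\mapsto\gamma_j^{-1}\phi\gamma_j$, such that
$\phi_j=z_j^{E_j}\phi z_j^{-E_j}$ is holomorphic along $D_j$.
\item $\cB\subset\cA$ is the subsheaf on which $(\phi_j,E_j)$ vanishes along
$D_j$, for all $j$.
\end{itemize}
The local generators $1$ and $z_j^{E_j}$ of $\cE$ define a principal
$H$-bundle. Its adjoint bundle is $\cA$, which acts on $\cE$ by right
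multiplication. A subscript $a$ denotes restriction to $\PP^1\times\{a\}$.

By semicontinuity, after replacing $U$ with a smaller polydisc we may assume
that the splitting types of $\cE_a$ and $\cB_a$ are constant. By Grauert's base
change theorem we may then assume that $\cE$ and $\cB$ are isomorphic to
pullbacks of bundles on $\PP^1$.

\begin{lemma}\label{GM}
Let $N=\dim\h$ and $\cB_a\cong\bigoplus_{i=1}^N\oo(d_i)$, with
$d_1\geq\dots\geq d_N$. Then $d_1\leq N-M/(eN)$.
\end{lemma}

\begin{proof}
Let $m$ be the first index with $d_m\geq d_{m+1}+2$, or $m=N$ if there is none.
Let $\cF\subseteq\cB$ be the sum of the first $m$ summands. Then
$\deg\cF_a\geq m(d_1-N)$, so it suffices to prove that $\deg\cF_a\leq-M/e$.

Put $\partial_j=\partial/\partial a_j$. Near $D_j$ this operator sends $\phi_j$
to $\partial_j\phi_j+[E_j,\phi_j]/z_j$, and $([E_j,\phi_j],E_j)=0$. It kills
$z_i$ for $i\neq j$. Hence $\partial_j\cB\subseteq\cB(D_j)$. The vector field
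$\delta=\partial_x+\sum_j\partial_j$ is holomorphic on $\PP^1\times U$ and
kills every $z_j$, so $\delta\cB\subseteq\cB$. The induced maps
\[\partial_j:\cF\to(\cB/\cF)(D_j),\qquad\delta:\cF\to\cB/\cF\]
are $\oo$-linear, and they vanish because $d_m>d_{m+1}+1$. So, off the $D_j$,
the subbundle $\cF$ is stable under all derivatives. It therefore consists of
the sections of $\cB$ with values in a fixed subspace
$\mathfrak m\subseteq\h$, which is stable under the monodromy.

Let $\cF'\supseteq\cF$ consist of the sections of $\cA$ with values in
$\mathfrak m$. Let $\omega\in\bigwedge^m\h$ be a unit vector spanning
$\bigwedge^m\mathfrak m$. Let $w_g\in\frac1e\Z$ be the least eigenvalue of
$\ad E_g$ on $\bigwedge^m\h$ for which $\omega$ has a nonzero component. Then
$\omega^{\otimes e}$ is a meromorphic section of $(\det\cF'_a)^{\otimes e}$, of
order $ew_{g_j}$ at $a_j$ and with no other zeros or poles. Since the operators
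$\ad E_g$ are self-adjoint and have sum zero,
\[\deg\cF'_a=M\sum_{g\in G^*}w_g\leq
M\sum_{g\in G^*}\langle(\ad E_g)\omega,\omega\rangle=0.\]
If the inequality is strict, then $\deg\cF_a\leq\deg\cF'_a\leq-M/e$.

If equality holds, $\omega$ is an eigenvector of every $\ad E_g$, so
$\mathfrak m$ is a nonzero ideal of $\h$. Its orthogonal for $(\ ,\ )$ is a
proper ideal, and hence omits some $E_g$. Thus $\cF_a\neq\cF'_a$ at each of the
$M$ points $a_j$ with $g_j=g$, and $\deg\cF_a\leq-M$.
\end{proof}

From now on we fix $M>eN(N+2\#G)$. In both cases we then have
\begin{equation}\label{vanishing}
H^0(\PP^1,\cB_a(m))=0\qquad\text{for all }m\leq2\#G.
\end{equation}

\begin{proposition}\label{existence}
There is a fundamental matrix at every $a\in U$, depending holomorphically on
$a$. If $f\in\h[x]$ has degree at most $2\#G$ and $(f(a_j),A_j)=0$ for all $j$,
then $f=0$.
\end{proposition}

\begin{proof}
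We first show that $H^0(\cA_a(-2))=0$. Since $\cE$ is a pullback from $\PP^1$,
it has a second derivative in the direction of $a_j$, without poles.
Subtracting it from $\partial_j$ gives an $\oo$-linear map
$\Gamma_j:\cE\to\cE(D_j)$ with polar part $s\mapsto-sE_j/z_j$. Let $\phi$ be a
section of $\cA_a$ vanishing twice at $\infty$. The form
$\mathrm{tr}(\phi\,\Gamma_j)\,dx$ on $\PP^1$ is holomorphic away from $a_j$,
where its residue is $-(\phi_j(a_j),E_j)$. This residue must vanish. Hence
$\phi$ is a section of $\cB_a(-2)$, and $\phi=0$ by (\ref{vanishing}).

By Grothendieck's theorem \cite{Gr}, a principal bundle on $\PP^1$ under a
connected reductive group is induced by a cocharacter. So our $H$-bundle has a
section $\Phi$ over $\C$ such that $x^{-\eta}\Phi$ is a section near $\infty$,
for some semisimple $\eta\in\h$ with integer eigenvalues. The bundle $\cA_a$ is
the sum of the $\oo(d)$, where $d$ runs over the eigenvalues of $\ad\eta$. By
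the first step these lie in $\{-1,0,1\}$.

By Proposition \ref{structure}, any two distinct weights of $H$ on $V_\chi$
differ by a root. So the eigenvalues of $\eta$ on $V_\chi$ differ by at most
$1$. The function $\Det_\chi(\Phi)\prod_jz_j^{-\chi(E_j)}$ is entire, has no
zeros and has polynomial growth, so it is constant. Thus
$\chi(\eta)=\chi(\mu)$, and the mean of the eigenvalues of $\eta$ on $V_\chi$
is the integer by which $\mu$ acts. They are therefore all equal, and
$\eta=\mu$. Since $\mu$ is central, $\Phi(0)^{-1}\Phi$ is a fundamental matrix.

Let $\cE'$ be obtained from $\cE$ by asking instead that $x^{-\mu}s$ be
holomorphic at $\infty$. We have shown that every $\cE'_a$ is trivial. The
fundamental matrix is its unique section with value $1$ at $0$, so it is
holomorphic in $a$ by base change.

Finally, for $f$ as in the statement, $\Phi^{-1}f\Phi$ is a section of
$\cB_a(2\#G)$, and it vanishes by (\ref{vanishing}).
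\end{proof}

For each $g\in G^*$ fix an index $j(g)$ with $g_{j(g)}=g$, and let $J$ be the
set of these indices.

\begin{lemma}\label{submersion}
The maps $a\mapsto\Phi_\infty\in H(\C)$ and
$a\mapsto(c_j)_{j\in J}\in H(\C)^J$ are submersions.
\end{lemma}

\begin{proof}
As in the derivation of Schlesinger's equations, $\partial_i\Phi\cdot\Phi^{-1}$
is single valued on $\PP^1$ and vanishes at $0$. Its only pole is a simple one
at $a_i$, with residue $-A_i$. Hence
\[\partial_i\Phi\cdot\Phi^{-1}=\frac{xA_i}{a_i(a_i-x)}.\]
In particular $\partial_i\Phi_\infty\cdot\Phi_\infty^{-1}=-A_i/a_i$. These
elements span $\h$, by Proposition \ref{existence} applied to constant
polynomials.

For $i\notin J$ and $j\in J$ we get
$\partial_ic_j\cdot c_j^{-1}=a_jA_i/(a_i(a_i-a_j))$. Suppose that
$(f_j)\in\h^J$ is orthogonal to the image of the differential of the second
map. The polynomial
\[f(x)=\prod_{j\in J}(x-a_j)^2\cdot\sum_{j\in J}\frac{a_jf_j}{x-a_j}\]
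satisfies $(f(a_i),A_i)=0$ for $i\notin J$, and it vanishes at $a_j$ for
$j\in J$. By Proposition \ref{existence} it is zero, so all the $f_j$ are zero.
\end{proof}

We now pass to number fields. In the next definition the list $(g_j)$ need not
be the one used above.

\begin{definition}\label{framed}
A \emph{framed cover} over $k$ is a $G$-Galois extension of $k(x)$, unramified
outside distinct points $a_1,\dots,a_n\in k^\times$, together with a
$k[x][G]$-generator $\alpha$ of the integral closure of $k[x]$. We require that
the resolvend $\Phi$ of $\alpha$ have, at suitable places above $0$, $a_j$ and
$\infty$, expansions of the form
\[\Phi\in1+x\,k[[x]][G],\qquad\Phi=C_j\cdot(x-a_j)^{L_{g_j}},\qquad
\Phi\in k((1/x))[G],\]
with $C_j\in k[[x-a_j]][G]^\times$, and that every $g\in G^*$ occur as some
$g_{j(g)}$. We put $c_j=C_j(a_j)$ and $A_j=c_jL_{g_j}c_j^{-1}$.
\end{definition}

From now on $\mu$ denotes the central element of case (I), and $\nu$ that of
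case (II).

\begin{proposition}\label{data}
There are a number field $k_0$, a framed cover over $k_0$, a Zariski open set
$W\subset\mathbb A^n$ of tuples of distinct nonzero elements, and a dominant
morphism $\psi:W\to H$, all defined over $k_0$, with the following properties.
\begin{enumerate}
\item The expansion of $x^{-\mu}\Phi$ at $\infty$ is a power series in $1/x$
with constant term $\Phi_\infty\in H(k_0)$.
\item Put $Q_i=\lfloor2A_{j(g_i)}\rfloor$. For every $k\supseteq k_0$ and
$b\in W(k)$ there is a $k$-morphism
$\Psi:\mathbb A^1\setminus\{b_1,\dots,b_n\}\to H$ with $\Psi(0)=1$, such that
$\Psi\cdot(x-b_i)^{Q_i}$ extends across $b_i$ as a morphism to $H$, and
$x^{-\nu}\Psi$ extends across $\infty$ with value $\psi(b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be the irreducible variety of pairs $(h,b)$, where $h\in H^J$ and $b$
is a tuple of distinct nonzero elements. Consider the conditions on $\Psi$ in
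(2), leaving its value at $\infty$ free, with
\[Q_i=h_{j(g_i)}\lfloor2L_{g_i}\rfloor h_{j(g_i)}^{-1}.\]
The conditions at the $b_i$ and at $\infty$ define an algebraic principal
$H$-bundle on $\PP^1\times Z$ over $\Q(\zeta)$. By Grothendieck's theorem it is
trivial on a fibre exactly when the associated vector bundle with fibre $\C[G]$
is. This is an open condition on $Z$. Where it holds, $\Psi$ is the unique
section with $\Psi(0)=1$. So $\Psi$ is defined over the field of definition of
$(h,b)$, and $\Psi_\infty=(x^{-\nu}\Psi)(\infty)$ is a morphism to $H$.

Let $Z^\circ$ be the Zariski open set on which, moreover, $\Psi_\infty$ is
submersive as a function of $b$. When $h=1$, the map $\Psi$ is a fundamental
matrix of case (II). So $Z^\circ$ is nonempty, by Proposition \ref{existence}
and Lemma \ref{submersion}, and its image in $H^J$ is open and dense. By Lemma
\ref{submersion} in case (I), there is $a\in U$ with algebraic coordinates such
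that $h=(c_j)_{j\in J}$ belongs to this image.

The $G$-cover $\pi:Y\to\PP^1$ branched at this $a$ is defined over $\bar\Q$. The
computation in Lemma \ref{local}(1), with $x-a_j$ in place of $\varpi$, shows
that the resolvend map identifies $\pi_*\oo_Y$ with $\cE_a$. Hence $\cE'_a$ is
defined over $\bar\Q$, and so is its unique section $\Phi$ with value $1$ at
the chosen point above $0$. The expansions of $\Phi$ are algebraic series, so
their coefficients lie in a number field $k_0$. We take $k_0$ totally complex,
containing $\zeta$ and the $a_j$, and large enough to define the cover. Let $W$
be the fibre of $Z^\circ$ above $h$, and let $\psi=\Psi_\infty$.
\end{proof}

\section{Construction of the extensions}\label{construction}

Consider a framed cover over $k$. Its fibre at
$t\in k\setminus\{a_1,\dots,a_n\}$ is a $G$-Galois algebra $K_t$, in which
$\alpha$ has an image $\alpha_t$.

\begin{lemma}\label{specialization}
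There is a finite set $S$ of primes of $k$, containing those dividing $\#G$,
such that in each of the following cases $K_t$ is tame at $\p$ and its ring of
integers has the indicated generator over $\oo_\p[G]$.
\begin{enumerate}
\item If $\p$ is any prime and $t$ is $\p$-adically close enough to $0$, the
generator is $\alpha_t$, and $\p$ splits completely.
\item If $\p\notin S$ and $v_\p(t-a_j)=0$ for all $j$, the generator is
$\alpha_t$.
\item If $\p\notin S$ and $v_\p(t-a_j)=m>0$, the generator is
$\varpi_\p^{-\lfloor mA_j\rfloor}\alpha_t$, and inertia is conjugate to
$\langle g_j^m\rangle$. For $m=1$ the generator is thus $\alpha_t$.
\item If $\p\notin S$ and $v_\p(t)=-1$, the generator is $y\alpha_t$, where
$y\in k_\p[G]^\times$ and $v_\p(\Det_\chi y)=\sum_j\chi(L_{g_j})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conjugates of $\alpha$ form a $k[x]$-basis of the integral closure. So
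substituting $t$ in any convergent expansion of $\Phi$ gives a resolvend of
$\alpha_t$. By Eisenstein's theorem, an algebraic series has positive radius of
convergence at every place and has integral coefficients at almost all primes.
Choose $S$ so that, outside $S$, the $a_j$ and their differences are units,
$\alpha$ is integral over $\oo_\p[x]$, and the series $C_j^{\pm1}$ and the
expansion at $\infty$ have integral coefficients. Comparing divisors gives
\begin{equation}\label{detphi}
\Det_\chi(\Phi)^e=\prod_j(1-x/a_j)^{e\chi(L_{g_j})}.
\end{equation}

In (1), the expansion at $0$ gives $\rr(\alpha_t)\in\oo_\p[G]^\times$, and
Lemma \ref{local} applies. In (2), $\alpha_t$ is integral and the discriminant
of its conjugates is a unit by (\ref{detphi}). In (4), the expansion at
$\infty$ gives $\rr(\alpha_t)\in k_\p[G]^\times$; take $y=\rr(\alpha_t)^{-1}$
and use (\ref{detphi}).

In (3), write $L=L_{g_j}$, $P=\lfloor mL\rfloor$ and
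$t-a_j=\varepsilon\varpi^m$. By (\ref{floor}),
\[\rr\big(\varpi^{-\lfloor mA_j\rfloor}\alpha_t\big)=
c_j\cdot\big(\varpi^{-P}c_j^{-1}C_j(t)\varpi^P\big)\cdot\varepsilon^L\cdot
\varpi^{L_{g_j^m}}.\]
We have $c_j^{-1}C_j(t)\equiv1\pmod{\p^m}$, and the eigenvalues of $P$ lie
between $0$ and $m-1$. So the factor in brackets is congruent to $1$ modulo
$\p$, and Lemma \ref{local} applies again.
\end{proof}

\begin{lemma}\label{sieve}
Let $b_1,\dots,b_n\in k$. Let $\Sigma$ be a finite set of primes containing
those of norm at most $n$ and those at which some $b_i$ is not integral. For
$\p\in\Sigma$, let $V_\p\subseteq k_\p$ be nonempty and open. Let $D$ be an
open ball around $1$ in $k_\infty$ of radius less than $1$. For every large
real number $s$ there is $t\in k\cap sD$ such that $t\in V_\p$ for
$\p\in\Sigma$, and
\[0\leq v_\p(t-b_i)\leq1\qquad\text{for all $i$ and all $\p\notin\Sigma$}.\]
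\end{lemma}

\begin{proof}
Let $d=[k:\Q]$. The elements which are integral outside $\Sigma$ and lie in all
the $V_\p$ contain a coset of a fractional ideal supported on $\Sigma$. This
coset has $(C+o(1))s^d$ points in $sD$, with $C>0$. Fix a bound $X$. By the
Chinese remainder theorem, the proportion of these points which satisfy our
condition at all $\p\notin\Sigma$ of norm at most $X$ tends to a limit which is
at least $\prod_{\p\notin\Sigma}(1-n/\mathrm N\p^2)>0$.

For large $s$, all the $t-b_i$ are nonzero elements of size $O(s)$ in a fixed
fractional ideal $\mathfrak b$ supported on $\Sigma$. A nonzero element of
$\mathfrak b\p^2$ has size $\gg\mathrm N\p^{2/d}$. By packing, the number of
nonzero elements of size $O(s)$ in $\mathfrak b\p^2$ is
$O(s^d/\mathrm N\p^2)$, uniformly in $\p$. So the primes of norm greater than
$X$ exclude $O(s^d/X)$ points. It suffices to take $X$ large.
\end{proof}

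Let $Z_+\subset H(k_\infty)$ be the group of central elements which act on each
$V_\chi$ by a positive real number, the same at all infinite places.

\begin{theorem}\label{main}
For every finite group $G$ there is a number field $k_0$ with the following
property. Let $k\supseteq k_0$ be a number field, let $\xi\in\St_0(k,G)$, and
let $S_0$ be a finite set of primes of $k$. Then there is a locally free
fractional left ideal $I\subset k[G]$ of class $\xi$, equal to $\oo_k[G]$ if
$\xi=1$, such that the following holds.

For every nonempty open set $\Omega\subseteq H(k_\infty)$ there are infinitely
many tame $G$-Galois field extensions $K/k$, completely split at $S_0$, with an
element $\beta\in K$ satisfying
\[\oo_K=I\beta,\qquad\rr_\infty(\beta)\in Z_+\Omega.\]
In particular, the lattices $\cL(K)z$ with $z\in Z_+$ contain a dense subset of
the orbit $I\cdot H(k_\infty)$.
\end{theorem}

\begin{proof}
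We use the field and the cover of Proposition \ref{data}. Let $S$ be as in
Lemma \ref{specialization}. We choose successively $I$, a point $b\in W(k)$,
and two elements $w$ and $t$ of $k$.

\emph{The ideal.} There is a finite set $T$ of primes, disjoint from
$S\cup S_0$, such that
\[\xi=\prod_{\p\in T}\big[\varpi_\p^{-1},\,m_\p[g_\p]-[g_\p^{m_\p}]\big]\]
with $g_\p\in G^*$ and $m_\p\geq1$. If $\xi=1$, start with $T$ empty. For each
$g\in G^*$, add to $T$ a further prime with $g_\p=g$ and $m_\p=1$. Define
\[I_\p=\oo_\p[G]\,\varpi_\p^{-\lfloor m_\p A_{j(g_\p)}\rfloor}
\quad(\p\in T),\qquad I_\p=\oo_\p[G]\quad(\p\notin T).\]
By (\ref{floor}), $I$ has class $\xi$. The primes with $m_\p=1$ do not affect
$I$.

\emph{The point $b$.} Since $\psi$ is dominant and all infinite places are
complex, $\psi(W(k_\infty))$ is dense in $H(k_\infty)$. Since $W(k)$ is dense
in $W(k_\infty)$, there is $b\in W(k)$ with $\psi(b)\Phi_\infty\in\Omega$. Let
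$\Psi$ be the corresponding map.

Choose a finite set $\Sigma\supseteq S\cup S_0\cup T$, containing the primes of
norm at most $n$, such that the following holds for $\p\notin\Sigma$: the $b_i$
are integral and distinct modulo $\p$, and $\Psi\cdot(x-b_i)^{Q_i}$ is a unit
of the group ring of $G$ over
$\oo_\p[x,\prod_{l\neq i}(x-b_l)^{-1}]$ for every $i$. The idempotents $Q_i$
are integral at these primes, by the choice of $S$.

\emph{The element $w$.} We have $\Psi(0)=1$ and
$(x^{-\nu}\Psi)(\infty)=\psi(b)$. So Lemma \ref{sieve}, applied with small
neighbourhoods $V_\p$ of $0$ and a small ball $D$, gives $w\in k$ and $s>0$
such that
\[I_\p\Psi(w)=I_\p\quad(\p\in\Sigma),\qquad
s^{-\nu}\Psi(w)\Phi_\infty\in\Omega,\]
and $0\leq v_\p(w-b_i)\leq1$ for $\p\notin\Sigma$. Let $T_i$ be the set of
primes outside $\Sigma$ which divide $w-b_i$. These sets are finite and
pairwise disjoint. By the choice of $\Sigma$, the ideal $I\Psi(w)$ has
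completions
\begin{equation}\label{completions}
I_\p\Psi(w)=\begin{cases}
I_\p&\text{if }\p\in T,\\
\oo_\p[G]\varpi_\p^{-Q_i}&\text{if }\p\in T_i,\\
\oo_\p[G]&\text{otherwise.}
\end{cases}
\end{equation}

\emph{The element $t$.} Apply Lemma \ref{sieve} to the points $a_j$ and the set
$\Sigma\cup\bigcup_iT_i$, with the following local conditions:
\begin{itemize}
\item $v_\p(t-a_{j(g_\p)})=m_\p$ for $\p\in T$;
\item $v_\p(t-a_{j(g_i)})=2$ for $\p\in T_i$;
\item $t$ is close to $0$ for $\p\in\Sigma\setminus T$.
\end{itemize}
At every other prime, case (2) of Lemma \ref{specialization} applies, or case
(3) with $m=1$. So $K=K_t$ is tame and splits completely at $S_0$. Comparing
Lemma \ref{specialization} with (\ref{completions}), we obtain
\[\oo_K=I\beta,\qquad\text{where }\beta=\Psi(w)\alpha_t.\]

The sieve gives such a $t$ with $t/s'$ arbitrarily close to $1$ and $s'$
arbitrarily large. Computing the resolvends at the infinite places from the
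expansion at $\infty$, we can therefore make $(s')^{-\mu}\rr_\infty(\alpha_t)$
as close to $\Phi_\infty$ as we wish. Then
\[s^{-\nu}(s')^{-\mu}\,\rr_\infty(\beta)=
s^{-\nu}\Psi(w)\cdot(s')^{-\mu}\rr_\infty(\alpha_t)\in\Omega,\]
and $s^{-\nu}(s')^{-\mu}\in Z_+$.

The primes of $T$ with $m_\p=1$ show that the image of $\gal(\bar k/k)$ in $G$
meets every conjugacy class. By Jordan's lemma it is $G$, so $K$ is a field. We
can add further such primes to $T$ without changing $I$, and they ramify in
$K$. This gives infinitely many fields.
\end{proof}

A \emph{metric} on $\oo_k[G]$ is a family, indexed by the infinite places of
$k$, of left $G$-invariant positive definite hermitian forms on $\C[G]$.
\emph{Rescaling} it means multiplying each form by a positive constant on each
isotypic component. If $\oo_K=\oo_k[G]\beta$, the Minkowski metric of $K$
defines the metric $X\mapsto\|X\rr_\infty(\beta)\|^2$, where $G$ is taken as an
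orthonormal basis at each place.

\begin{theorem}\label{shapes}
Let $k\supseteq k_0$. The rescalings of the metrics defined by normal integral
bases of tame $G$-Galois extensions of $k$ are dense in the space of all
metrics on $\oo_k[G]$ if and only if $G$ has no exceptional character.
\end{theorem}

\begin{proof}
Every metric has the form $\|Xy\|^2$ with $y\in k_\infty[G]^\times$, and
metrics correspond bijectively to the elements $yy^\dagger$. Rescaling amounts
to multiplying $y$ by a central unit. Let $\tilde H$ be the reductive group
generated by $H$ and the central units. If there is no exceptional character,
then $\tilde H(k_\infty)=k_\infty[G]^\times$ by Proposition \ref{structure},
and density follows from Theorem \ref{main} with $\xi=1$.

Otherwise $\dim\tilde H<\#G$. By Theorem \ref{upper}, and the last paragraph of
its proof applied to $\tilde H$, the elements $y$ which occur lie in a closed
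set that is a countable union of cosets $y_0\tilde H(k_\infty)$. The map
$y\mapsto yy^\dagger$ is proper, so the image of this set is closed. Since
$\tilde H$ is stable under $\dagger$, the image of each coset has real
dimension $\dim\tilde H$ at each place, whereas the space of metrics has real
dimension $\#G$ at each place. So the image has measure zero, and it is not
dense.
\end{proof}

\begin{example}
The image of $G$ in a free representation has at most one involution, and its
abelian subgroups are cyclic. If it is a nonabelian group of prime power order,
it is therefore generalized quaternion, and the character is real valued of
degree $2$. It follows that simple groups, symmetric groups and groups of prime
power order have no exceptional character.

On the other hand, the faithful characters of degree $3$ of the nonabelian
group $C_7\rtimes C_9$ are exceptional. For this group Theorem \ref{upper}
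links the shapes of the components belonging to $\chi$ and $\bar\chi$, although
the $G$-invariance of the metric imposes no relation between them.\qed
\end{example}

\begin{theorem}\label{classes}
Let $k\supseteq k_0$, and let $\langle R(k,G)\rangle$ be the group generated by
the realizable classes. Then
\[\langle R(k,G)\rangle^e\subseteq\St_0(k,G)\subseteq R(k,G).\]
In particular, the realizable classes of order prime to $\#G$ form a group,
namely the part of $\St(k,G)$ of order prime to $\#G$.
\end{theorem}

\begin{proof}
The inclusions follow from Proposition \ref{upperclasses} and Theorem
\ref{main}. For the last assertion, note that
$\St(k,G)^e\subseteq\St_0(k,G)$ and that a class of order prime to $\#G$ is a
power of its own $e$-th power.
\end{proof}

\begin{question}
Does Theorem \ref{main} hold for every totally complex $k$ containing $\zeta$?
\end{question}

A positive answer would in particular solve the inverse Galois problem for $G$
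over these fields.

\section{Perfect groups and the groups $\SL_2(q)$}\label{perfect}

The gap between $\St_0(k,G)$ and $\St(k,G)$ is governed by the finite abelian
group $B(G)=\Lambda/\Lambda_0$. A pole of the specialization parameter accounts
for one generator of it.

\begin{proposition}\label{cyclic}
Let $G$ be perfect, and suppose that $B(G)$ is cyclic. There is a number field
$k_1$ such that $R(k,G)=\St(k,G)$ for every $k\supseteq k_1$.
\end{proposition}

\begin{proof}
Choose a list of elements of $G$ whose classes add up to a generator of $B(G)$.
In $B(G)$ we have $[g^{-1}]=-[g]$. So the sum does not change if we append
quadruples $(g,h,g^{-1},h^{-1})$ or pairs $(g,g^{-1})$, or delete identity
elements. Since $G$ is perfect, we obtain in this way a list $g_1,\dots,g_n$ in
$G^*$ with product $1$, containing every element of $G^*$, such that
$\lambda=\sum_j[g_j]$ generates $B(G)$.

By Riemann's existence theorem there is a $G$-cover over $\bar\Q$ with these
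local monodromies at nonzero rational points $a_j$. The integral closure of
$\bar\Q[x]$ is torsion free and generically free of rank one over
$\bar\Q[x][G]$, which is a product of matrix rings over a principal ideal
domain. It is therefore free. We normalize a generator so that its resolvend is
$1$ at a point above $0$. By the computation in Lemma \ref{local}(1), this gives
a framed cover over some totally complex number field $k_1$ containing $\zeta$.

Let $k\supseteq k_1$ and $\xi\in\St(k,G)$. Since
$\Lambda=\Z\lambda+\Lambda_0$, we can write
\[\xi=[\varpi_\q,\lambda]\prod_{\p\in T}
\big[\varpi_\p^{-1},\,m_\p[g_\p]-[g_\p^{m_\p}]\big],\]
with distinct primes outside the set $S$ of Lemma \ref{specialization}. As
before, we arrange that every $g\in G^*$ occurs as some $g_\p$ with $m_\p=1$.

Apply Lemma \ref{sieve} to the $a_j$ and a large set
$\Sigma\supseteq S\cup T\cup\{\q\}$. We require that $v_\q(t)=-1$, that
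$v_\p(t-a_{j(g_\p)})=m_\p$ for $\p\in T$, and that $t$ be close to $0$ at the
other primes of $\Sigma$. By Lemma \ref{specialization} and Jordan's lemma,
$K_t/k$ is a tame field extension. Its ring of integers has class $\xi$; here
we use that $\Det(\oo_\q[G]^\times)=\prod_\chi\oo_\q^\times$, because
$\q\nmid\#G$. The opposite inclusion is Proposition \ref{upperclasses}.
\end{proof}

\begin{theorem}
Let $q\geq4$ be a prime power, and let $G$ be $\SL_2(q)$ or $\PSL_2(q)$. There
is a number field $k_1$ such that
\[R(k,G)=\St(k,G)\]
for every number field $k\supseteq k_1$. In particular, Conjecture \ref{conj}
holds for $G$ over all these fields.
\end{theorem}

\begin{proof}
Both groups are perfect, and $B(\PSL_2(q))$ is a quotient of $B(\SL_2(q))$. By
Proposition \ref{cyclic}, it suffices to show that the $\ell$-part of
$B(\SL_2(q))$ is cyclic for every prime $\ell$. Since $[g^m]=m[g]$, this part
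is generated by the classes of the elements of $\ell$-power order. It is
therefore cyclic whenever all such elements are conjugate into one cyclic
subgroup.

If $\ell\nmid q$, each such element is conjugate into one of two cyclic tori,
of orders $q-1$ and $q+1$. The $\ell$-part of one of these tori is central, and
hence contained in the other torus.

If $\ell\mid q$, each nontrivial such element is conjugate to
$u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ for some
$b\in\F_q^\times$. We have $u(b)^m=u(mb)$, and $u(b)$ is conjugate to $u(c^2b)$
for all $c\in\F_q^\times$. If $q$ is even or is an odd power of $\ell$, then
$\F_q^\times=\F_\ell^\times(\F_q^\times)^2$, so $u(b)$ is conjugate to a power
of $u(1)$. In the remaining case $\ell$ is odd and $-1$ is a square in $\F_q$.
Then $[u(b)]$ is killed by both $2$ and $\ell$, so it is zero.
\end{proof}

\end{document}
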